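\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Scale invariant Fourier restriction to polynomial surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

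\begin{abstract}
We prove the affine restriction conjecture for polynomial graphs in $\R^3$: the extension operator with affine surface measure is bounded on the whole scaling line $q=2p'>3$, with a constant depending only on $q$ and the degree. The curvature may vanish or change sign. We also obtain the full conjectured range for compact real analytic surfaces in $\R^3$, and for graphs of convex polynomials in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $\phi$ be a real polynomial on $\R^n$, $n\geq2$, and parametrize its graph by $\Phi(\xi):=(\phi(\xi),\xi)$. The affine surface measure of the graph is
$$
d\mu:=H^{\frac1{n+2}}\,d\xi,\qquad H:=|\det\nabla^2\phi|,
$$
and we define extension operators by
$$
\cE f(z):=\int e^{iz\cdot\Phi(\xi)}f(\xi)\,d\xi,\qquad \cE_\mu f:=\cE(fH^{\frac1{n+2}}),\qquad z=(t,x)\in\R^{1+n}.
$$
The inequality
\begin{equation}\label{E:main}
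\|\cE_\mu f\|_q\leq C\|f\|_{L^p(\mu)}
\end{equation}
is affine invariant on the scaling line $q=\frac{n+2}np'$. Unless $H\equiv0$, stationary phase shows that it requires
$$
q>q_0:=\tfrac{2(n+1)}n.
$$
The affine restriction conjecture for polynomials predicts that \eqref{E:main} holds on this entire part of the line, with $C$ independent of the coefficients of $\phi$.

For nonvanishing curvature there has been much recent progress. In the elliptic case, OpenAI reached the threshold $q_0$, first in $\R^3$ \cite{OA1} and then through local smoothing \cite{OA2} (see also \cite{Wang}), and Chung \cite{Chung} obtained the scaling line for spheres. For negative curvature in $\R^3$, Stovall \cite{Stovall} showed how to pass to the scaling line when $\phi=\xi_1\xi_2$. The best known range is $q>\frac{22}7$. It is due to Demeter--Wu \cite{DW} and Guo--Liu--Xi \cite{GLX} off the line, and to Craig--Stovall \cite{CS} on the line, under a finite type hypothesis that covers analytic surfaces.

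When the curvature may vanish, the general results are of Stein--Tomas type. Carbery--Kenig--Ziesler \cite{CKZ} proved \eqref{E:main} with $p=2$ for homogeneous polynomials on $\R^2$, and raised the question of uniformity. Oberlin \cite{Oberlin} proved uniform Lorentz space estimates under multiplicity hypotheses, and Li \cite{Li} treated smooth surfaces in $\R^3$ with an $\eps$ loss.

We settle the conjecture in $\R^3$, and for convex polynomials in all dimensions.

\begin{theorem}\label{T:main}
Let $\phi$ be a real polynomial on $\R^n$ of degree at most $D$. Assume that $n=2$ or that $\phi$ is convex. Then \eqref{E:main} holds whenever $q=\frac{n+2}np'>\frac{2(n+1)}n$, with $C$ depending only on $n$, $D$, and $q$.
\end{theorem}

The proof also applies to analytic surfaces.

\begin{theorem}\label{T:analytic}
Let $\Sigma$ be a compact subset of a real analytic surface in $\R^3$, with Gaussian curvature $K_\Sigma$ and surface measure $\sigma$, and let $d\mu:=|K_\Sigma|^{1/4}d\sigma$. Then $\|\widehat{f\,d\mu}\|_q\leq C_{\Sigma,p,q}\|f\|_{L^p(\mu)}$ whenever $q>3$ and $q\geq2p'$.
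\end{theorem}

In particular, Stein's restriction conjecture holds, scaling line included, for every compact analytic surface of nonvanishing curvature in $\R^3$. We do not treat indefinite Hessians when $n\geq3$, or the scaling line for surfaces that are merely smooth.

\subsection*{Terminology}
Implicit constants may depend on the dimension, on $D$, and on the exponents, including $\eps$; other dependence will be indicated. We write $Q_0:=[-1,1]^n$, $\jp x:=(1+|x|^2)^{1/2}$, and $B_r$ for the ball of radius $r$ about $0$. The spectrum $\spec u$ is the support of $\hat u$. In each dimension $d$, we fix a Schwartz function $\eta$ with $|\eta|\geq1$ on $[-1,1]^d$ and a function $\omega\sim\jp x^{-10d}$, both with spectrum in $B_1$. We set $\omega_r:=r^{-d}\omega(\cdot/r)$.

We freely use the standard uniform finiteness properties of semialgebraic sets \cite{DM}. In particular, a polynomial map has boundedly many nondegenerate preimages of each point, so changes of variables lose only a constant.

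If $T(\tau,\xi)=(a\tau+b\cdot\xi,L\xi)$, with $a>0$ and $L$ invertible, then $T$ takes the graph of $\phi$ to the graph of a polynomial $\phi^T$, and multiplies $\mu$ by $|\det T|^{n/(n+2)}$. The hypotheses and conclusion of Theorem~\ref{T:main} are invariant under these maps. Those with $|\det T|=1$ form a group $\cG$.

\subsection*{Outline of proof}
We first prove a uniform $L^{q_0}(\mu)\to L^{q_0}(B_R)$ estimate with loss $R^\eps$. Section~2 introduces a class of weights, large enough to majorize any function in $L^{n+1}$. In Section~3, we prove a Loomis--Whitney inequality for these weights, which makes a weighted broad--narrow argument possible. In Section~4, we deduce a weighted $L^2$ estimate for $\cE$. Uniformity comes from compactness: near each fixed polynomial it suffices to perform one step of the induction on scales, and the size of the step may depend on that polynomial.

We then remove the loss. It suffices to bound $\int_E|\cE_\mu f|$ when $|f|\leq\chi_\Omega$, $\mu(\Omega)=1$, and $|E|=\lambda$ is large. We can afford a loss of $\lambda^\eps$, but $R$ need not be controlled by $\lambda$. In Section~5, we show that the significant part of $\Omega$ lies in $\lambda^C$ caps, each of which has polynomially bounded geometry in its own affine coordinates. In Section~6, we group the caps into clusters. The local estimate applies to each cluster, and the extensions from different clusters live on nearly disjoint sets.

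\subsection*{Acknowledgements}
The use of quaternionic Monge--Amp\`ere potentials in this subject is due to \cite{OA2}. We claim no novelty for Proposition~\ref{P:majorant} or for the elliptic estimate in Proposition~\ref{P:elliptic}; we prove them in the form that we need. Section~3 uses the method of Bourgain--Guth \cite{BG}, together with Guth's multiscale use of Loomis--Whitney \cite{Guth1} and his device of removing several subspaces \cite{Guth2}. Induction over all polynomials of a given degree appears in the decoupling theory of Li--Yang \cite{LY}. The changes of variables in Section~5 are modeled on \cite{Christ,Oberlin}, and the sparse families in Section~6 are Tao's \cite{Tao}.

\section{Superharmonic weights}

In this section and the next, $d\geq2$ is arbitrary. We write points of the quaternionic space $\HH^d$ as $(x,y,b)\in\R^d\times(\R^d)^2\times\R^d$, so that the $j$th quaternion is $(x_j,y_j,b_j)\in\R\times\R^2\times\R$. A smooth real function $u$ is plurisubharmonic (psh) if it is subharmonic on every right quaternionic line; equivalently, its quaternionic Hessian $\Hess u$ is nonnegative. Let $\cM(u_1,\dots,u_d)$ be the mixed Moore determinant of the Hessians, and let $\cM(u):=\cM(u,\dots,u)$. We need the following results of Alesker; see \cite[\S\S1.1, 2.1, and Theorem~2.2.1]{Al1} and \cite[Theorem~0.1.4]{Al2}.

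\begin{itemize}
\item[(A1)] The mixed determinant is symmetric, multilinear, and nonnegative on nonnegative matrices. If $u_j$ depends only on the $j$th quaternion, then $d!\,\cM(u_1,\dots,u_d)=\prod\Delta u_j$.
\item[(A2)] The operator $u\mapsto\cM(u,u_2,\dots,u_d)$ is formally self-adjoint.
\item[(A3)] If $F>0$ is smooth on a closed ball, there is a smooth psh $u$ with $\cM(u)=F$ that vanishes on the boundary. If $u,v$ are psh on a closed ball and $\cM(u)\leq\cM(v)$, then $u-v$ attains its minimum on the boundary.
\end{itemize}

Let $\cW_d$ be the set of smooth positive functions $w$, independent of $b$, for which $-w$ is psh. We regard them as superharmonic functions of $(x,y)\in\R^{3d}$. For functions independent of $b$, (A2) permits integration by parts over $\R^{3d}$.

The class $\cW_d$ is closed under sums, translations, and mollification. It is also closed under the parallel sum $(\sum w_j^{-1})^{-1}$, which is an increasing concave function of the $w_j$. A real linear map $\R^k\to\R^d$ extends to a quaternionic linear map, and so pulls $\cW_d$ back into $\cW_k$. The basic examples are the functions $\jp{(x_j-a,y_j)}^{-1}$, since $-\Delta\jp\cdot^{-1}=3\jp\cdot^{-5}$ on $\R^3$.

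For $w\in\cW_d$ and a symmetric convex body $G\subseteq\R^d$, set
$$
w_G(x):=\inf_{(x+G)\times G^2}w,\qquad w_r:=w_{[-r,r]^d},\qquad \|u\|_w^2:=\int_{\R^d}w_1|u|^2.
$$
If $P=x+G$, we also write $w(P):=w_G(x)$. When $x+G\subseteq x'+G'$,
\begin{equation}\label{E:Harnack}
w_{G'}(x')\leq w_G(x)\leq|G|^{-3}\int_{(x+G)\times G^2}w\lesssim\bigl(|G'|/|G|\bigr)^3w_{G'}(x').
\end{equation}
For the last inequality, make $G'$ comparable to a ball by a linear map and use the mean value inequality. It follows that $w_1(x)\lesssim\jp{x-x'}^{3d}w_1(x')$. Moreover, the convolution $\tilde w$ of $w$ with a fixed nonnegative bump function satisfies
\begin{equation}\label{E:mollify}
\tilde w(x',y)\sim w_1(x),\qquad |x'-x|+|y|\lesssim1.
\end{equation}

The next lemma is a version of B\l ocki's inequality \cite{Blocki}.

\begin{lemma}\label{L:Blocki}
Let $-w$ be psh on an open subset $U$ of $\HH^d$ or of $\R^{3d}$, and assume that $\{w\geq s\}$ is compact for every $s>\lambda$. For $\rho\geq2$, let $U_\rho$ be the part of $U$ where $x\in[-\rho,\rho]^d$ and $y\in[-2,2]^{2d}$. Then
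$$
\int_{U_\rho}(w-\lambda)_+^d\lesssim(\log\rho)^d\int_{\{w>\lambda\}}\cM(-w).
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Blocki}]
Let $v_j:=\int_{-\rho}^{\rho}\jp{(x_j-a,y_j)}^{-1}da$. Then $0<v_j\lesssim\log\rho$, and $\cM(-v_1,\dots,-v_d)\gtrsim1$ on $U_\rho$. If $h$ is smooth, convex, and increasing, then $\Hess(-h(w))\leq h'(w)\Hess(-w)$. If also $h(w)$ has compact support, (A1) and (A2) give
$$
\int h(w)\cM(-v_j,\dots)=\int v_j\cM(-h(w),\dots)\lesssim\log\rho\int h'(w)\cM(-w,\dots),
$$
where the dots denote any psh functions. Apply this for $j=1,\dots,d$, starting from a mollification of $h=(\cdot-s)_+^d$, and let $s\downarrow\lambda$.
\end{proof}

For $w\in\cW_d$ and $v\in\R^{d-1}$, define
$$
m_R(v):=\sup_{z\in\R^d}\ \inf_{|t|\leq R}w\bigl(z+t(1,-v),0\bigr).
$$

\begin{proposition}\label{P:majorant}
Let $R\geq2$, and let $V\geq0$ be a function on $\Z^d\cap[-2R,2R]^d$ with $\|V\|_{\ell^d}=1$. There exists $w\in\cW_d$ such that $w_1\gtrsim V$ and
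$$
\|m_R\|_{L^d(B_1)}\lesssim R^{-1}(\log R)^2.
$$
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:majorant}]
Choose $0\leq F\in C_c^\infty(\R^{3d})$ with $\int F\lesssim1$ and $F\geq V(z)^d$ on $(z,0)+[-5,5]^{3d}$ for each $z$. Let $\chi$ be a bump function equal to $1$ on $[-2,2]^d$. For large $L$, use (A3) to solve
$$
\cM(-w^L)=F(x,y)\chi(b/L)+L^{-3d}
$$
on the ball of radius $10dL$, with $-w^L$ psh and zero on the boundary. Then $w^L\geq0$. Comparison with quadratic functions on unit balls gives $w^L\gtrsim V(z)$ when $(x,y)\in(z,0)+[-4,4]^{3d}$ and $b\in[-\frac32L,\frac32L]^d$. By Lemma~\ref{L:Blocki},
\begin{equation}\label{E:wL}
\int_{U_\rho}(w^L)^d\lesssim L^d(\log\rho)^d.
\end{equation}

Average $w^L$ over translations by $b\in[-L,L]^d$, and convolve with a bump function supported in the unit ball. By superharmonicity, the integral of $w^L$ over a ball of fixed radius is controlled by its integral over the concentric unit ball. So by \eqref{E:wL} and H\"older's inequality, the averaged functions and their derivatives are locally bounded, uniformly in $L$. Their $b$-derivatives involve only a set of $b$'s of measure $O(L^{d-1})$, and hence tend to $0$. A subsequence therefore converges to some $w^0\in\cW_d$.

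Let $w$ be a mollification of the parallel sum of $w^0$ and the $d$ functions $R\jp{(x_j,y_j)}^{-1}$. Since $V\leq1$, we have
\begin{equation}\label{E:w props}
w_1\gtrsim V,\qquad w(x,0)\sim w_1(x)\lesssim R\jp x^{-1},\qquad\int_{B_\rho}w_1^d\lesssim(\log\rho)^d.
\end{equation}

The function $m_R$ is essentially constant at scale $R^{-1}$. Let $\{v_i\}$ be an $R^{-1}$-separated subset of $B_1$ on which $m_i:=m_R(v_i)\geq R^{-1}$, and let $z_i$ nearly attain the supremum defining $m_i$. By \eqref{E:w props}, $|z_i|\lesssim R^2$.

If $|v-v_i|\leq R^{-1}$, the pullback of $w$ under $t\mapsto z_i+t(1,-v)$ is a positive superharmonic function on $\R^3$ that is $\gtrsim m_i$ on $[-R,R]\times[-1,1]^2$. The Newtonian potential of this box is $O(\log R)$, so the minimum principle gives
$$
w\bigl(z_i+t(1,-v),0\bigr)\gtrsim\frac{m_iR}{t\log R},\qquad R^3\leq t\leq2R^3.
$$
As $t$ and $v$ vary, these points fill boundedly overlapping sets of volume $\sim R^{3d}R^{1-d}$. Thus \eqref{E:w props} gives $R^{1-d}\sum m_i^d\lesssim R^{-d}(\log R)^{2d}$, which suffices.
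\end{proof}

The following property of our weights is stronger than what one obtains by averaging in one coordinate at a time.

\begin{lemma}\label{L:product}
Let $w\in\cW_d$, $K\geq2$, and $A_1,\dots,A_d\subseteq\Z\cap[-K,K]$. If $w_1\geq1$ on a nonempty set $E\subseteq\prod A_j$, then
$$
\#E\lesssim K(\log K)^d\,\frac{\prod_j\#A_j}{\min_j\#A_j}\,w_K(0).
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:product}]
By \eqref{E:Harnack}, we may assume that $K$ is large. After subdividing the $A_j$, it suffices to prove $\#E\lesssim K(\log K)^dr^{d-1}w_K(0)$ when every $\#A_j\leq r$ and $\lambda:=r/K$ is at most a small constant.

Let $g$ be the parallel sum of $w$ and the $d$ functions $\sum_{a\in A_j}\jp{(x_j-a,y_j)}^{-1}$. Then $g\gtrsim1$ on the unit neighborhood of $E\times\{0\}$, while $g\leq\lambda$ outside $B_{2dK}$. By Lemma~\ref{L:Blocki},
$$
\#E\lesssim(\log K)^d\int_{B_{2dK}}\cM(-g).
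$$
We bound the integral by the Chern--Levine--Nirenberg argument. Let $\chi_0,\dots,\chi_{d-1}$ be bump functions at scale $K$, with $\chi_0=1$ on $B_{2dK}$ and $\chi_{i+1}=1$ on $\supp\chi_i$. Let $\cM_i$ denote $\cM$ with $i$ entries $|(x,y)|^2$ and $d-i$ entries $-g$. Moving one Hessian from $g$ to $\chi_i$,
$$
\int\chi_i\cM_i\lesssim K^{-2}\int_{\supp\nabla\chi_i}g\,\cM_{i+1}.
$$
We use $g\leq\lambda$ when $i<d-1$, and $g\leq w$ when $i=d-1$. Since $\cM_d$ is constant, \eqref{E:Harnack} gives $\int\chi_0\cM_0\lesssim\lambda^{d-1}K^dw_K(0)$.
\end{proof}

Taking the $A_j$ as large as possible gives a weak type bound for $w_1$. Summing over $O(\log K)$ levels, we see that the average of $w_1$ over $x+[-K,K]^d$ is $\lesssim(\log K)^{d+1}w_K(x)$. Consequently, if $G\subseteq B_K$ is a symmetric convex body and $\spec u$ lies in a translate of a bounded dilate of its polar body, then
\begin{equation}\label{E:average}
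\|u\|_w^2\lesssim(\log K)^{d+1}\int w_G|u|^2.
\end{equation}
Indeed, choose coordinates in which $G$ is comparable to $[-K,K]^d$. The old $w_1$ is bounded by a multiple of the new one, and $|u|^2\lesssim|u|^2*\omega_K$.

\section{Transversality and weighted orthogonality}

Throughout this section, $w\in\cW_d$, and $\pi_j$ is the projection that deletes the $j$th coordinate.

\begin{lemma}\label{L:LW}
For $K\geq2$ and functions $g_j\geq0$ on $\Z^{d-1}$,
$$
\sum_{x\in\Z^d\cap[0,K)^d}w_1(x)\min_jg_j(\pi_jx)\lesssim K^{1+\eps}w_K(0)\sum_j\|g_j\|_{\ell^1}.
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:LW}]
By the layer cake formula and a decomposition into $O(\log K)$ levels of $w_1$, it suffices to show that if $w_1\geq1$ on a nonempty set $E\subseteq\Z^d\cap[0,K)^d$, then
\begin{equation}\label{E:LW}
w_K(0)\gtrsim K^{-a-\eps},\qquad\text{where}\quad K^{-a}:=\frac{\#E}{K\max_j\#\pi_jE}.
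\end{equation}
Note that $0\leq a\leq1$. Fix a large integer $J$, and let $N:=J^3$. We may assume that $K=M^N$ with $M$ a large integer. For $k\in\{0,\dots,N\}^d$, partition $[0,K)^d$ into $k$-boxes, with sides $M^{N-k_j}$.

Refining $E$ by a factor $K^{o(1)}$, we may assume that for each $k$, the $k$-boxes meeting $E$ contain the same number of points of $E$, up to a factor $K^{o(1)}$. (Pigeonhole the numbers of points in the boxes through a given point. Then repeatedly delete boxes that retain less than a fraction $(\log K)^{-C}$ of their original points.) Let $X$ be uniformly distributed on $E$. We measure entropy in base $K$, and let $h(k)$ be the entropy of the $k$-box containing $X$. Let $\ell(k)$ be the minimum of $\log_Kw(P)$ over the $k$-boxes $P$ meeting $E$.

For $k\leq k'$, set
$$
\Delta(k,k'):=\tfrac1N\sum_j(k_j'-k_j)-h(k')+h(k),\qquad\Delta_j:=\Delta\bigl(k,k+(k_j'-k_j)e_j\bigr).
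$$
Inside any $k$-box meeting $E$, the union of the $k'$-boxes meeting $E$ has density $K^{-\Delta(k,k')+o(1)}$, and its projection to the $j$th axis has density $K^{-\Delta_j+o(1)}$. Rescaling the $k$-box to $[0,K)^d$ and applying Lemma~\ref{L:product},
\begin{equation}\label{E:step}
\ell(k')-\ell(k)\leq\max_j\Delta_j+\Bigl(\Delta(k,k')-\sum_j\Delta_j\Bigr)+o(1).
\end{equation}
We will sum this along a path from $0$ to $(N,\dots,N)$, chosen to balance the $\Delta_j$ and to make the terms in parentheses small.

Let $X_{j,1},\dots,X_{j,N}$ be the base $M$ digits of $X_j$, from coarsest to finest, and set
$$
a_{j,i}:=\tfrac1N-\Ent(X_{j,i}\mid X_{j,1},\dots,X_{j,i-1},\pi_jX)\in[0,\tfrac1N].
$$
By the chain rule, $\sum_ia_{j,i}\leq a$. Since conditioning reduces entropy, $\Delta_j\leq\sum_{k_j<i\leq k_j'}a_{j,i}$. Divide the digits of $X_j$ into at most $aJ^2+1$ consecutive blocks $X_j^1,X_j^2,\dots$, on each of which $\sum a_{j,i}\leq J^{-2}+J^{-3}$. For all other $s\in\Z$, let $X_j^s$ be empty.

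Given offsets $o_j\in\{0,\dots,J-1\}$, consider the path whose $s$th step reveals the blocks $X_j^{s-o_j}$, $1\leq j\leq d$. It has at most $aJ^2+J$ steps, so the terms $\max_j\Delta_j$ sum to at most $a+O(1/J)$. At step $s$, the term in parentheses in \eqref{E:step} is a sum of conditional mutual informations,
$$
\sum_{j=2}^dI\Bigl(X_j^{s-o_j};\,(X_i^{s-o_i})_{i<j}\Bigm|\text{the blocks revealed before step }s\Bigr).
$$
Sum the $j$th term over $o_j$, with $s$ and the other offsets fixed. By the chain rule, the result is at most the entropy of $(X_i^{s-o_i})_{i<j}$, and these entropies sum over $s$ to at most $d$. Thus, for some choice of offsets, the terms in parentheses contribute at most $d^2/J$.

Since $\ell(N,\dots,N)\geq-o(1)$, we obtain $\ell(0)\geq-a-O(1/J)-o(1)$. This is \eqref{E:LW}.
\end{proof}

Lemma~\ref{L:LW} involves a minimum in place of a geometric mean, so it can only be iterated when the $d$ functions have comparable sizes at every scale. We will arrange this by pigeonholing. For an integer $K\geq1$ and $z\in K\Z^d$, let $\eta_z:=\eta((\cdot-z)/K)$, so that $\sum_z|\eta_z|^2\sim1$.

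\begin{proposition}\label{P:broad}
For each $\eps>0$ there are integers $N\geq2$ and $A$, depending only on $d$ and $\eps$, with the following property. Let $R\geq1$, $M:=\lfloor R^{1/N}\rfloor$, and $0<\kappa<1$. Let $\{u_\theta\}$ be a family of $O(M^d)$ functions in $L^2$, with spectra in a fixed ball. Suppose that there are unit vectors $v_\theta$ such that
$$
|v_\theta\cdot(\zeta-\zeta')|\lesssim M^{-1}|\zeta-\zeta'|+R^{-1},\qquad\zeta,\zeta'\in\spec u_\theta.
$$
Then one can assign $A$ hyperplanes through $0$ to each $z\in K\Z^d$ so that
\begin{equation}\label{E:broad}
\sum_z\Bigl(\sum_{\theta\in\Theta(z)}\|\eta_zu_\theta\|_w\Bigr)^2\lesssim_{\kappa,K}R^\eps\sum_\theta\int w_R|u_\theta|^2.
\end{equation}
Here $\Theta(z)$ is the set of $\theta$ for which $v_\theta$ has distance at least $\kappa$ from each of these hyperplanes.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:broad}]
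We allow constants to depend on $\kappa$ and $K$, and assume that $R$ is large. Taking $N$ large, we may lose a factor $M^C$, with $C$ depending only on $d$. Let $\gamma:=\eps/4$ and
$$
e_{\theta,i}:=|u_\theta|^2*\omega_{M^i},\quad0\leq i\leq N,\qquad e:=\sum_\theta e_{\theta,N}.
$$
The left side of \eqref{E:broad} is $\lesssim M^d\sum_z\sum_{\theta\in\Theta(z)}w_1(z)e_{\theta,0}(z)$. Since $w_1\lesssim R^{3d}w_R$, we may discard the pairs $(z,\theta)$ with $e_{\theta,0}(z)\leq R^{-4d}e(z)$.

For the remaining pairs, $R^{-5d}\lesssim e_{\theta,i}(z)/e(z)\lesssim R^d$ for all $i$. So at each $z$, the remaining $\theta$ fall into at most $A=A(d,\eps)$ classes, within which each $e_{\theta,i}(z)$ is constant up to a factor $M^\gamma$. In each class, either some $d$ of the $v_\theta$ have determinant at least $\kappa^d$ in absolute value, or all lie at distance less than $\kappa$ from a hyperplane. We assign these hyperplanes to $z$.

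Losing $M^C$, we may therefore fix $\theta_1,\dots,\theta_d$ with transverse directions. Let $E$ be the set of $z$ at which they belong to the same class. We must bound $\sum_{z\in E}w_1(z)e_{\theta_1,0}(z)$.

Take nested grids of parallelepipeds, whose $i$th generation has edges $M^iv_{\theta_j}$. The function $e_{\theta,i}$ is essentially constant on each $P$ of generation $i$; let $e_{\theta,i}(P)$ be its value at the center. Set
$$
S_i:=\sum_P|P|\,w(P)\sum_je_{\theta_j,i}(P),
$$
where the sum is over the $P$ of generation $i$ that meet $E$. For these $P$, we have $\sum_je_{\theta_j,i}(P)\lesssim M^\gamma\min_je_{\theta_j,i}(P)$.

For $i<N$, the spectrum of $e_{\theta_j,i}$ lies in
$$
\{k:|k|\leq M^{-i},\ |k\cdot v_{\theta_j}|\lesssim M^{-i-1}\}.
$$
Divide a parallelepiped $P'$ of generation $i+1$ into $M^{d-1}$ columns $Y$ parallel to $v_{\theta_j}$. Reproducing the nonnegative function $e_{\theta_j,i}$ by a Schwartz kernel adapted to these columns, we obtain
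$$
\sum_Y|Y|\sup_Ye_{\theta_j,i}\lesssim|P'|\,e_{\theta_j,i+1}(P').
$$
Now apply Lemma~\ref{L:LW} in each $P'$ that meets $E$, with the suprema over the columns as the $g_j$. This gives $S_i\lesssim M^{2\gamma}S_{i+1}$. Hence $S_0\lesssim R^{2\gamma}S_N\lesssim R^{2\gamma}\sum_j\int w_R|u_{\theta_j}|^2$.
\end{proof}

We call a $C^2$ submanifold \emph{elliptic} if, at each point, its second fundamental form is positive definite in some normal direction. This includes curves of nonvanishing curvature and, by convention, finite sets.

\begin{proposition}\label{P:elliptic}
Let $\Gamma$ be a compact subset of an elliptic submanifold of $\R^l$, and let $\pi:\R^d\to\R^l$ be a linear surjection. Suppose that the sets $\pi(\spec u_j)$ have diameter $O(\delta)$ and lie within $\delta^2$ of $\Gamma$, and that each $\delta$-ball meets $O(1)$ of them. If $\delta$ is sufficiently small, depending on $\Gamma$, $\pi$, $\eps$, and these constants, then
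$$
\Bigl\|\sum_ju_j\Bigr\|_w^2\leq\delta^{-\eps}\sum_j\|u_j\|_w^2.
$$
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:elliptic}]
Constant factors may be absorbed into $\delta^{-\eps}$. By \eqref{E:mollify}, the restriction of $w_1$ to an affine subspace is comparable to $w_1'$ for some weight $w'$ on that subspace. So by Fubini's theorem, it suffices to prove the inequality after any fixed affine projection of the spectra. We localize, and project onto the span of the tangent space and a suitable normal. After enlarging $\delta$ and splitting into $O(1)$ subfamilies, we may assume that $d=k+1$ and
$$
\spec u_j\subseteq\{(\tau,\xi):|\xi-\xi_j|\leq\delta,\ |\tau-\psi(\xi)|\leq\delta^2\}.
$$
Here the $\xi_j\in[-1,1]^k$ are $\delta$-separated, $\frac12\leq\nabla^2\psi\leq2$ on $\R^k$, and $\psi$ and $\nabla\psi$ vanish at $0$. Let $\mathfrak D(\delta)$ be the best constant over all such data. We prove $\mathfrak D(\delta)\lesssim\delta^{-\eps}$ for every $\eps$ by induction on $k$; the case $k=0$ is trivial.

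Let $\kappa$ be a small dyadic constant, $K:=\kappa^{-2}$, and $R:=\delta^{-2}$. Group the $u_j$ according to the dyadic cubes $\theta$ of side $\sim M^{-1}$ that contain the $\xi_j$, and apply Proposition~\ref{P:broad}, with $v_\theta$ normal to the graph. Since $w_R\sim w_R*\omega_R$, orthogonality bounds the right side of \eqref{E:broad} by $CR^\eps\sum\|u_j\|_w^2$.

For each $z$, it remains to consider the $\kappa$-cubes $\sigma$ that contain some $\theta\notin\Theta(z)$. Their normals lie within $O(\kappa)$ of $A$ hyperplanes, and we fix one of these. After a rotation in $\xi$, the cubes in question satisfy $|\partial_k\psi-c|\lesssim\kappa$, for some $c=O(1)$. The function
$$
\tilde\psi(\xi'):=\min_s\bigl(\psi(\xi',s)-cs\bigr)
$$
obeys the same Hessian bounds as $\psi$. Let $u_\sigma$ be the sum of the $u_j$ with $\xi_j\in\sigma$. The map $(\tau,\xi)\mapsto(\tau-c\xi_k,\xi')$ sends the spectra of the $\eta_zu_\sigma$ to within $O(\kappa^2)$ of the graph of $\tilde\psi$, above boundedly overlapping $O(\kappa)$-balls. By the inductive hypothesis, the total contribution of these cubes, summed over $z$, is $\lesssim\kappa^{-\eps}\sum_\sigma\|u_\sigma\|_w^2$.

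Finally, apply \eqref{E:average} and parabolic rescaling to each $u_\sigma$. The relevant body $G$ is a $\kappa^{-1}\times\kappa^{-2}$ tube, so $w_G\lesssim w_1$. We obtain
$$
\mathfrak D(\delta)\leq C_\kappa\delta^{-2\eps}+C\kappa^{-2\eps}\mathfrak D(\delta/\kappa),
$$
with $C$ independent of $\kappa$. For small $\kappa$, iteration gives $\mathfrak D(\delta)\lesssim\delta^{-3\eps}$.
\end{proof}

\section{A uniform local estimate at the endpoint}

From now on, $d=n+1$. Let $\cP$ be the compact set of polynomials that obey the hypotheses of Theorem~\ref{T:main}, vanish at $0$, and satisfy $|\nabla\phi|\leq1$ on $Q_0$. The following is an inequality of the type conjectured by Stein for arbitrary weights, for which it is false in general \cite{CairoEtAl}.

\begin{proposition}\label{P:weighted}
For $\phi\in\cP$, $w\in\cW_d$, $R\geq1$, and $f\in L^2(Q_0)$,
\begin{equation}\label{E:weighted}
\|\eta(t/R)\cE f\|_w^2\lesssim R^{1+\eps}\int|f|^2\,m_R(\nabla\phi)\,d\xi.
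\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:weighted}]
Write $u:=\eta(t/R)\cE f$ and $u_\sigma:=\eta(t/R)\cE(f\chi_\sigma)$. Let $\mathfrak K(R)$ be the best constant in the inequality $\|u\|_w^2\leq\mathfrak K(R)R\int|f|^2m_R(\nabla\phi)$, over all $\phi,w,f$. We have
\begin{equation}\label{E:trivial}
\|w_R\|_\infty\leq m_R(v),\qquad|v|\leq1,
\end{equation}
so \eqref{E:Harnack} and Plancherel's theorem give $\mathfrak K(R)\lesssim R^{3d}$.

Call $\sigma\subseteq Q_0$ \emph{$\delta$-flat} if it lies in a rectangle, with sides between $\delta$ and $O(1)$, on which $\phi$ is within $O(\delta)$ of an affine function with gradient $O(1)$. Map this rectangle to $Q_0$, subtract the affine function and a constant, and divide by $C\delta$. By equivalence of norms on polynomials, the result belongs to $\cP$. The dual change of variables multiplies $t$ by $C\delta$ and takes normal lines to normal lines. The preimage of the unit cube is a body $G$ of diameter $O(\delta^{-1})$. Thus \eqref{E:average} gives
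\begin{equation}\label{E:rescale}
\|u_\sigma\|_w^2\lesssim\delta^{-\eps}\,\mathfrak K(C\delta R)\,R\int_\sigma|f|^2m_R(\nabla\phi),\qquad R\geq\delta^{-1}.
\end{equation}

\begin{lemma}\label{L:one step}
Let $\phi_0\in\cP$, $\eps>0$, and let $\delta_0$ be a small dyadic number. There are finitely many dyadic $\delta\leq\delta_0$, and for each a finite family $\cS_\delta$ of subsets of $Q_0$ with overlap at most $D+1$, such that the following holds for all $\phi$ near $\phi_0$ and all large $R$. Each $\sigma\in\cS_\delta$ is $\delta$-flat, and
$$
\|u\|_w^2\leq C_1\sum_\delta\delta^{-\eps}\sum_{\sigma\in\cS_\delta}\|u_\sigma\|_w^2+C_2R^{1+\eps}\|w_R\|_\infty\|f\|_2^2.
$$
Here $C_1$ depends only on $D$, $\phi_0$, and $\eps$, while $C_2$ may also depend on $\delta_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:one step}]
After a rotation, $\phi_0$ is a linear function plus a polynomial $\psi(\xi_1,\dots,\xi_k)$. We take $k\geq0$ minimal.

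\emph{Case 1: $k\leq1$ or $\psi$ is convex.} We claim that there are closed semialgebraic sets $\emptyset=Z_{-1}\subseteq Z_0\subseteq\dots\subseteq Z_k=\R^k$ such that the graph of $\psi$ over each $Z_i\setminus Z_{i-1}$ is an elliptic $i$-manifold, or is empty. This is trivial for $k=0$. For $k=1$, take $Z_0=\{\psi''=0\}$.

If a convex polynomial is affine on a segment, then it is affine on the whole line, and its derivative in that direction is constant everywhere. So by minimality, a convex $\psi$ is strictly convex, and $\nabla\psi$ is injective. It follows that on any smooth submanifold $Y\subseteq\R^k$, the form $\nabla^2\psi|_{TY}$ is positive definite on a dense set. Otherwise its kernel would have constant positive dimension on an open subset of $Y$, and $\nabla\psi$ would be constant along a curve tangent to this kernel. The claim now follows by stratification and downward induction on $i$.

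Starting with the given $\delta_0$, choose dyadic $\delta_0>\delta_1>\dots>\delta_{k+1}$ successively, as follows. Let
$$
Z_i^*:=(Z_i\cap\overline{B_n})\setminus\bigcup_{l<i}U_l,
$$
which is a compact subset of $Z_i\setminus Z_{i-1}$. Choose $\delta_{i+1}$ so small that Proposition~\ref{P:elliptic} applies to the graph over $Z_i^*$. Let $U_i$ be the open $c\delta_{i+1}^2$-neighborhood of $Z_i^*$, with $c$ small. Cut $U_i\setminus\bigcup_{l<i}U_l$ by the grid of $\delta_{i+1}$-cubes, and let $\cS_{\delta_{i+1}}$ consist of the preimages in $Q_0$ of the pieces.

Together these sets partition $Q_0$. For $\phi$ near $\phi_0$ and $R$ large, they have the required flatness, and Proposition~\ref{P:elliptic} applies to each of the $k+1$ families. The lemma follows, with $C_1=k+1$ and $C_2=0$.

\emph{Case 2: $n=k=2$.} For every unit vector $e\in\R^3$, the polynomial $P_e:=e\cdot(1,-\nabla\phi_0)$ is now nonzero. Call a line in $\R^2$ a \emph{ruling} if $\phi_0$ is affine on it. The top degree part of $\phi_0$ vanishes in the direction of a ruling, so the rulings have at most $D$ directions.

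For each such direction, tile the plane by strips of width $\delta_0$. For $\delta\leq\delta_0$, a \emph{$\delta$-cell} is an atom of the partition generated by all these strips and the dyadic $\delta$-squares. For $\delta<\delta_0$, let $\cS_\delta$ consist of the $\delta$-cells. Let $\cS_{\delta_0}$ consist of the $\delta_0$-cells, together with the strips at distance at most $\delta_0$ from a parallel ruling. All of these sets are to be intersected with $Q_0$. They have the required overlap and, for $\phi$ near $\phi_0$, the required flatness.

Let $A$ be as in Proposition~\ref{P:broad}, and fix $\mathbf e=(e_1,\dots,e_A)\in(S^2)^A$. The zero set $Z$ of $\prod_aP_{e_a}$ consists of $O(1)$ rulings, $O(1)$ points, and a one-dimensional manifold over which the graph of $\phi_0$ has nonvanishing curvature. Let $U$ be a union of $O(1)$ of our strips and $\delta_0$-cells, containing a neighborhood of these rulings and points in $Q_0$. Two nonparallel strips share $O_{\phi_0}(1)$ cells. Hence $\chi_U$ is a linear combination of $O_{\phi_0}(1)$ functions $\chi_\sigma$, $\sigma\in\cS_{\delta_0}$, with bounded coefficients.

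Let $Z^*$ be the closure of $(Z\cap Q_0)\setminus U$. Choose a dyadic $\delta=\delta(\mathbf e)<\delta_0$ so small that Proposition~\ref{P:elliptic} applies to the graph over $Z^*$. For all $\mathbf e'$ near $\mathbf e$ and all small $\kappa$,
\begin{equation}\label{E:narrow}
\xi\in Q_0\setminus U,\quad\min_a|P_{e_a'}(\xi)|\leq10\kappa\qquad\Longrightarrow\qquad\dist(\xi,Z^*)<c\delta^2.
\end{equation}
By compactness, finitely many $\mathbf e$ and a single $\kappa$ serve for all $\mathbf e'\in(S^2)^A$. Let $\delta_*$ be the least of the resulting $\delta(\mathbf e)$.

Apply Proposition~\ref{P:broad} with $K=\delta_*^{-3}$, taking for the $\theta$ the intersections of the $\delta_*$-cells with dyadic squares of side $\sim M^{-1}$. By Plancherel's theorem, the right side of \eqref{E:broad} is $\lesssim R^{1+\eps}\|w_R\|_\infty\|f\|_2^2$.

Fix $z$, let $\mathbf e'$ list the normals of its hyperplanes, and take $U,Z^*,\delta$ as in \eqref{E:narrow}. Write $\beta_z:=\sum_{\theta\in\Theta(z)}\|\eta_zu_\theta\|_w$. For each $\delta$-cell $\sigma$ outside $U$, let $u_\sigma'$ be the sum of the $u_\theta$ with $\theta\subseteq\sigma$ and $\theta\notin\Theta(z)$. If $\phi$ is near $\phi_0$ and $R$ is large, then by \eqref{E:narrow}, $\spec(\eta_zu_\sigma')$ lies within $\delta^2$ of the graph of $\phi_0$ over $Z^*$. Proposition~\ref{P:elliptic} gives
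$$
\Bigl\|\sum_\sigma\eta_zu_\sigma'\Bigr\|_w^2\leq\delta^{-\eps}\sum_\sigma\|\eta_zu_\sigma'\|_w^2\leq2\delta^{-\eps}\Bigl(\sum_{\sigma\in\cS_\delta}\|\eta_zu_\sigma\|_w^2+\beta_z^2\Bigr).
$$
Moreover,
$$
\|\eta_zu_U\|_w^2\lesssim_{\phi_0}\sum_{\sigma\in\cS_{\delta_0}}\|\eta_zu_\sigma\|_w^2,\qquad\Bigl\|\eta_z\Bigl(u-u_U-\sum_\sigma u_\sigma'\Bigr)\Bigr\|_w\leq\beta_z.
$$
The families $\cS_\delta$ do not depend on $z$, so summing over $z$ proves the lemma.
\end{proof}

We return to Proposition~\ref{P:weighted}. By Lemma~\ref{L:one step}, \eqref{E:trivial}, and \eqref{E:rescale}, the best constant for $\phi$ near $\phi_0$ and large $R$ is at most
$$
C_2R^\eps+CC_1\sum_\delta\delta^{-2\eps}\mathfrak K(C\delta R).
$$
For each $\phi_0$, choose $\delta_0$ so small that $C\delta_0\leq\frac12$ and $CC_1\sum_{\delta\leq\delta_0}\delta^{-2\eps}(C\delta)^{3\eps}\leq\frac12$. Finitely many of the resulting neighborhoods cover $\cP$. Induction on $R$ now gives $\mathfrak K(R)\lesssim R^{3\eps}$.
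\end{proof}

\begin{corollary}\label{C:local}
Let $\phi$ obey the hypotheses of Theorem~\ref{T:main}. If $R\geq2$, $|\nabla\phi|\leq R$ on $Q_0$, and $f$ is supported in $Q_0$, then
$$
\|\cE_\mu f\|_{L^{q_0}(B_R)}\lesssim R^\eps\|f\|_{L^{q_0}(\mu)}.
$$
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{C:local}]
The pair $(q_0,q_0)$ lies on the scaling line. Replacing $R$ by $R^2$, we may therefore assume that $\phi\in\cP$. The function $u:=\eta(t/R)\cE_\mu f$ has bounded spectrum, and $q_0=2d'$. By duality, there is a $V$ as in Proposition~\ref{P:majorant} such that, with $w$ its majorant,
$$
\|u\|_{L^{q_0}(B_R)}^2\lesssim\sum_zV(z)\,(|u|^2*\omega)(z)\lesssim\|u\|_w^2.
$$
By \eqref{E:weighted} and H\"older's inequality,
$$
\|u\|_w^2\lesssim R^{1+\eps}\int|f|^2H^{\frac2{n+2}}m_R(\nabla\phi)\leq R^{1+\eps}\|f\|_{L^{q_0}(\mu)}^2\Bigl(\int_{Q_0}m_R(\nabla\phi)^dH\Bigr)^{\frac1d}.
$$
Changing variables to $v=\nabla\phi$, the last factor is $\lesssim R^{-1}(\log R)^2$.
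\end{proof}

\section{An inverse theorem for the affine extension operator}

In this section and the next, $\Omega\subseteq\{H>0\}$ and $E\subseteq\R^d$ are measurable, and
\begin{equation}\label{E:setup}
\mu(\Omega)=1,\qquad|f|\leq\chi_\Omega,\qquad|E|=\lambda\geq2.
\end{equation}
For $T\in\cG$ and $\rho\geq2$, the \emph{cap} $S(T,\rho)$ is the set of $\xi$ such that, at the corresponding point of the transformed graph,
$$
|\nabla\phi^T|\leq\rho,\qquad\|\nabla^2\phi^T\|\leq\rho,\qquad\|(\nabla^2\phi^T)^{-1}\|\leq\rho.
$$

\begin{proposition}\label{P:inverse}
There is a partition $\Omega=\Omega_0\cup\Omega_1\cup\dots\cup\Omega_J$, with $J\leq\lambda^C$, such that $\int_E|\cE_\mu(f\chi_{\Omega_0})|\leq3$ and each $\Omega_j$, $j\geq1$, lies in a cap $S(T_j,\lambda^C)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:inverse}]
We will first control the normals, and then the Hessian. Define
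$$
\nu:=H^{-\frac1{n+2}}(1,-\nabla\phi).
$$
Under $T\in\cG$, this vector is replaced by $T^{-t}\nu$. For every symmetric convex set $B\subseteq\R^d$,
\begin{equation}\label{E:nonconc}
\mu(\{\nu\in B\})\lesssim|B|.
\end{equation}
Indeed, $(s,\xi)\mapsto s(1,-\nabla\phi(\xi))$ has Jacobian $s^nH$, and we integrate over $0<s<H^{-1/(n+2)}$.

Suppose that $\Omega'\subseteq\Omega$ and $\int_E|\cE_\mu(f\chi_{\Omega'})|\geq s\lambda$. By Cauchy--Schwarz,
$$
s^2\lambda\leq\int_{\Omega'}\int_{\Omega'}\bigl|\widehat{\chi_E}(\Phi(\xi)-\Phi(\xi'))\bigr|\,d\mu\,d\mu.
$$
Let $F:=\{|\widehat{\chi_E}|\geq s^2\lambda/2\}$. Since $|\widehat{\chi_E}|\leq\lambda$ and $\|\widehat{\chi_E}\|_2^2\sim\lambda$,
\begin{equation}\label{E:pairs}
|F|\lesssim s^{-4},\qquad\mu^{\otimes2}\bigl(\{(\xi,\xi')\in(\Omega')^2:\Phi(\xi)-\Phi(\xi')\in F\}\bigr)\geq s^2/2.
\end{equation}

Take first $s=\lambda^{-1}$. By H\"older's inequality, the set of $(\xi_0,\dots,\xi_n)\in(\Omega')^d$ with $\Phi(\xi_0)-\Phi(\xi_j)\in F$ for all $j\geq1$ has measure at least $(s^2/2)^n$. The map
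$$
(\xi_0,\dots,\xi_n)\mapsto\bigl(\Phi(\xi_0)-\Phi(\xi_j)\bigr)_{j=1}^n
$$
from $\R^{nd}$ to itself has Jacobian $|\det((1,-\nabla\phi(\xi_j))_{j=0}^n)|$. So the integral of $|\det(\nu(\xi_0),\dots,\nu(\xi_n))|$ over our set, with respect to $\mu^{\otimes d}$, is $\lesssim|F|^n$. Therefore
\begin{equation}\label{E:small det}
\mu^{\otimes d}\bigl(\{(\xi_j)\in(\Omega')^d:|\det(\nu(\xi_0),\dots,\nu(\xi_n))|\leq\lambda^C\}\bigr)\geq\lambda^{-C}.
\end{equation}
To exploit this, we use a variant of a result of Gressman \cite{Gressman}.

\begin{lemma}\label{L:ellipsoid}
Let $m$ be a measure on $\R^d$, of mass at most $1$, that vanishes on hyperplanes through $0$. If $m^{\otimes d}(\{|\det|\leq\gamma\})\geq\alpha$, then some centered ellipsoid of volume $\lesssim\gamma$ has mass $\gtrsim\alpha^C$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:ellipsoid}]
Consider $d$ groups of $d+1$ vectors. By $d$ applications of H\"older's inequality, on a set of measure at least $\alpha^{(d+1)^d}$, every choice of one vector from each group has $|\det|\leq\gamma$. Let $Y_i$ be the Minkowski sum of the segments $[-y,y]$, with $y$ in the $i$th group. By multilinearity, the mixed volume of $Y_1,\dots,Y_d$ is $\lesssim\gamma$. By the Alexandrov--Fenchel inequality, it is at least $\prod|Y_i|^{1/d}$. So some $|Y_i|\lesssim\gamma$.

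Thus the tuples $(y_1,\dots,y_{d+1})$ whose $d\times d$ minors are all $O(\gamma)$ have measure $\gtrsim\alpha^C$. By symmetry, we may also require that $y_1,\dots,y_d$ give the largest minor, which is almost surely nonzero. Then $y_{d+1}\in\sum_{i\leq d}[-y_i,y_i]$, by Cramer's rule. Fubini's theorem finishes the proof.
\end{proof}

By \eqref{E:nonconc} and \eqref{E:small det}, the lemma applies to the image of $\mu|_{\Omega'}$ under $\nu$. Every centered ellipsoid is the image of a ball under some $T^t$, $T\in\cG$. So if $\int_E|\cE_\mu(f\chi_{\Omega'})|\geq1$, there is a $T\in\cG$ with
$$
\mu\bigl(\Omega'\cap\{|T^{-t}\nu|\leq\lambda^C\}\bigr)\geq\lambda^{-C}.
$$
We remove such sets $\Omega_1',\Omega_2',\dots$ from $\Omega$ one at a time. After $J\leq\lambda^C$ steps, the remainder contributes at most $1$ to the integral over $E$.

Now fix $j$. Changing variables, we may assume that $T_j$ is the identity, so that $|\nu|\leq\lambda^C$ on $\Omega_j'$. Let $s:=(J\lambda)^{-1}$. By \eqref{E:nonconc}, the part of $\Omega_j'$ where the first component of $\nu$ is less than $\lambda^{-C'}$ has measure at most $s$, if $C'$ is large. It contributes at most $1/J$, and we discard it. On the rest, $H$, $H^{-1}$, and $|\nabla\phi|$ are at most $\lambda^C$.

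Let $\Omega'$ be the remaining part where $\|(\nabla^2\phi)^{-1}\|>\Lambda$. Suppose that it contributes more than $1/J$, so that \eqref{E:pairs} holds. Set
$$
W(\xi,\xi'):=(\nabla^2\phi(\xi))^{-1}\bigl(\nabla\phi(\xi)-\nabla\phi(\xi')\bigr).
$$
By Cramer's rule, the map
$$
(\xi,\xi')\mapsto\bigl(\Phi(\xi)-\Phi(\xi'),\,(\partial_i\phi(\xi))_{i\neq l}\bigr)
$$
has Jacobian $H(\xi)|W_l|$. Hence the integral of $|W|$ over the set of pairs in \eqref{E:pairs} is at most $\lambda^C|F|$. On the other hand, if $|W|\leq\Lambda^{1/2}$, then $\nabla\phi(\xi')$ lies within $\Lambda^{-1/2}$ of a hyperplane determined by $\xi$. By \eqref{E:nonconc}, such $\xi'\in\Omega'$ have measure at most $\lambda^C\Lambda^{-1/2}$. Altogether,
$$
s^2\leq\lambda^Cs^{-4}\Lambda^{-1/2},
$$
which is false when $\Lambda$ is a large power of $\lambda$. So we may discard $\Omega'$ as well.

On the set $\Omega_j$ that is left, $\|\nabla^2\phi\|\leq H\Lambda^{n-1}\leq\lambda^C$. We let $\Omega_0$ consist of the remainder and everything discarded.
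\end{proof}

\section{Extensions of functions supported on caps}

We will use the following form of Tao's covering lemma \cite{Tao} twice, once in $\R^d$ and once in $\cG$.

\begin{lemma}\label{L:sparse}
Let $X$ be a finite pseudometric space, and let $0<r_0<\dots<r_N$, with $r_{i+1}\geq2r_i$. Then $X$ can be partitioned into $O_N((\#X)^{2/N})$ families, each of which is covered, for some $i<N$, by closed balls of radius $2r_i$ with $r_{i+1}/2$-separated centers.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:sparse}]
For each $x$, there is an $i<N$ with $\#B(x,r_{i+1})\leq(\#X)^{1/N}\#B(x,r_i)$. Sort the points by this $i$ and by the dyadic size of $\#B(x,r_i)$. In each class, take a maximal subset with mutual distances greater than $2r_i$. The $r_i$-balls about its points are disjoint, so each point has at most $2(\#X)^{1/N}$ others within $r_{i+1}/2$. Now color the points greedily.
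\end{proof}

\begin{lemma}\label{L:cap}
Let $|f|\leq\chi_\Omega$ be supported in $S(T,\rho)$, and let $E_f:=\{|\cE_\mu f|\geq\rho^{-1}\}$. Then $E_f$ is covered by $\rho^C$ translates of $T^tB_1$, with $C$ independent of $\eps$, and
$$
\|\cE_\mu f\|_{L^{q_0}(E_f)}\lesssim\rho^\eps\|f\|_{L^{q_0}(\mu)}.
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:cap}]
We may assume that $T$ is the identity, and we may replace $\rho$ by a fixed power of itself. The cap has $O(1)$ connected components. Any two points of a component are joined within it by a semialgebraic path of bounded complexity. Each $\partial_i\phi$ is monotone on $O(1)$ pieces of the path, so $\nabla\phi$ has variation $O(\rho)$, and the path has length $O(\rho^2)$.

Components of Lebesgue measure less than $\rho^{-C}$ contribute at most $\frac1{2\rho}$ to $|\cE_\mu f|$, so it suffices to treat one of the others. By the Remez inequality, $|\nabla\phi|\leq\rho^C$ on a cube containing that component. After a translation and a change of variables in $\cG$ of norm at most $\rho^C$, we may thus assume that
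\begin{equation}\label{E:normal}
\supp f\subseteq\tfrac12Q_0,\qquad\|\nabla\phi\|_{C^2(Q_0)}\leq\rho,\qquad\|(\nabla^2\phi)^{-1}\|\leq\rho\ \text{ on }\supp f.
\end{equation}

Let $g:=fH^{1/(n+2)}$, and let $r\geq\rho^{C_1}$, with $C_1$ large. Let $\theta$ range over the cubes in a grid of side $r^{-2}$ that meet $\supp f$. On each $\theta$, $H$ is constant up to a factor $2$, and $|\partial_e^2\phi|\gtrsim\rho^{-1}$ for some unit vector $e$. Hence
$$
\Bigl|\,|\theta|^{-1}\int_\theta e^{iz\cdot\Phi}\,d\xi\Bigr|\lesssim r^3|z|^{-1/2},
$$
by van der Corput's lemma if $|x|\leq2\rho|t|$, and by integration by parts otherwise.

Suppose that $\{z_k\}$ is an $r^{10}$-separated set of at most $r$ points. Let $g_k$ be the function equal on each $\theta$ to the average of $ge^{iz_k\cdot\Phi}$ over $\theta$. Schur's test for the Gram matrix of these exponentials gives
\begin{equation}\label{E:Bessel}
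\sum_k|g_k|^2\lesssim|\theta|^{-1}\int_\theta|g|^2\qquad\text{on }\theta.
\end{equation}
In particular, $\sum_k|\cE g(z_k)|^2\lesssim\|g\|_2^2\lesssim\rho$. Taking $r=\rho^{C_1}$, we see that $E_f$ contains only $O(\rho^3)$ points that are $r^{10}$-separated. So $E_f$ is covered by $\rho^C$ unit balls.

Apply Lemma~\ref{L:sparse} to their centers, with $r_0$ a large power of $\rho$ and $r_{i+1}:=2(3r_i)^{10}$. This divides $E_f$ into $O_N(\rho^{C/N})$ parts. Each part is covered by balls $B(z_k,r)$, with $\{z_k\}$ as above and $r=3r_i\leq\rho^{C_N}$. For $|z|\leq r$,
$$
|\cE g(z_k+z)-\cE g_k(z)|\lesssim\rho r^{-1}\|g\|_1\leq\rho r^{-1}.
$$
So $|\cE g(z_k+z)|\leq2|\cE g_k(z)|$ whenever $z_k+z\in E_f$. By Corollary~\ref{C:local}, for any $\eps'>0$,
\begin{equation}\label{E:local used}
\|\cE g_k\|_{L^{q_0}(B_r)}^{q_0}\lesssim r^{\eps'}\int|g_k|^{q_0}H^{\frac{1-q_0}{n+2}}\,d\xi.
\end{equation}
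Since $q_0\geq2$, \eqref{E:Bessel} implies that $\sum_k|g_k|^{q_0}\lesssim|\theta|^{-1}\int_\theta|g|^{q_0}$ on $\theta$. The sum of \eqref{E:local used} over $k$ is therefore $\lesssim r^{\eps'}\int|f|^{q_0}d\mu$. We conclude by taking $N$ large, and then $\eps'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We will show that under \eqref{E:setup},
\begin{equation}\label{E:goal}
\int_E|\cE_\mu f|\lesssim\lambda^{\frac1{q_0'}+\eps}.
\end{equation}
For $q>q_0$ and small $\eps$, the right side is at most $|E|^{1/q'}$. The corresponding bound is trivial when $|E|<2$, and we can always arrange that $\mu(\Omega)=1$ by multiplying $\phi$ by a constant. Thus \eqref{E:goal} gives uniform restricted weak type estimates at every point of the scaling line with $q>q_0$. Since $p<q$ at these points, real interpolation gives the theorem.

Apply Proposition~\ref{P:inverse}, and equip $\cG$ with the pseudometric
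$$
\dist(T,T'):=\log\max\{\|T'T^{-1}\|,\|T(T')^{-1}\|\}.
$$
If $\dist(T,T')\leq\log\rho$, then $S(T',\rho)\subseteq S(T,\rho^C)$. In the other direction, the least singular value of $T'T^{-1}$ is at most $e^{-\dist(T,T')/d}$. So a translate of $T^tB_1$ meets a translate of $(T')^tB_1$ in a set of measure $\lesssim e^{-\dist(T,T')/d}$.

Apply Lemma~\ref{L:sparse} to $T_1,\dots,T_J$, with $r_i:=L^{i+1}\log\lambda$ and $L$ a large constant. We obtain $O_N(\lambda^{C/N})$ families. Fix one of them, and merge those $\Omega_j$ whose $T_j$ are assigned to the same ball. This produces at most $J$ disjoint sets
$$
\Omega^k\subseteq S(T^k,\rho),\qquad\rho:=e^{Cr_i},
$$
with $J\lambda\leq\rho\leq\lambda^{C_N}$ and $\dist(T^k,T^l)\geq Lr_i/2$ for $k\neq l$. The constant $C$ does not depend on $L$.

Let $f_k:=f\chi_{\Omega^k}$ and $E_k:=E\cap\{|\cE_\mu f_k|\geq\rho^{-1}\}$. By the covering statement in Lemma~\ref{L:cap}, for $L$ large,
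$$
|E_k\cap E_l|\leq\rho^Ce^{-Lr_i/(2d)}\leq J^{-2},\qquad k\neq l.
$$
Thus $\sum|E_k|\leq\lambda+1$. By Lemma~\ref{L:cap} and H\"older's inequality,
$$
\sum_k\int_E|\cE_\mu f_k|\lesssim\frac{J\lambda}\rho+\rho^{\eps'}\sum_k|E_k|^{\frac1{q_0'}}\mu(\Omega^k)^{\frac1{q_0}}\lesssim\lambda^{C_N\eps'}\lambda^{\frac1{q_0'}}.
$$
We sum over the families and add the contribution of $\Omega_0$. Taking $N$ large and then $\eps'$ small gives \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:analytic}]
By H\"older's inequality, we may assume that $q=2p'$. After localizing and dilating, $\Sigma$ lies in the graph over $Q_0$ of a function $\phi$ that is analytic near $100Q_0$, and $d\mu=H^{1/4}d\xi$. Constants may now depend on $\phi$.

We repeat the arguments of Sections~5 and~6, with $\Omega$ and all caps contained in $Q_0$. The bounds on multiplicities, components, and paths hold uniformly over all affine images of the graph, because the globally subanalytic sets form an o-minimal structure \cite{DM}. It remains to justify \eqref{E:normal} and \eqref{E:local used}.

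Let $h$ range over the span of $1$ and finitely many derivatives of $\phi$. The functions $\partial_e^jh(\xi)$ are analytic in $\xi$, $e$, and the coefficients of $h$. Rings of analytic germs are Noetherian, so locally one of these functions lies in the ideal generated by its predecessors. Differentiating that relation and using compactness, we find an $N$ such that
$$
|\partial_e^Nh|\lesssim\sum_{j<N}|\partial_e^jh|\qquad\text{on }100Q_0,\quad|e|\leq1.
$$
Parametrize any segment $I$ by the unit interval. By Gronwall's inequality, $(h,h',\dots,h^{(N-1)})$ then has essentially constant norm. The sublevel set estimate for functions with a large derivative gives, in the original variables,
$$
\sup_I|h|+|I|\sup_I|h'|\lesssim(|I|/|I'|)^N\sup_{I'}|h|
$$
for every measurable $I'\subseteq I$. Using polar coordinates about a point where $|h|$ is largest, we obtain the Remez inequality on every convex subset of $100Q_0$. These estimates are affine invariant.

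Now enclose the component considered in Lemma~\ref{L:cap} in a parallelogram comparable to its convex hull, and map the parallelogram to $\frac12Q_0$. The preceding estimates give \eqref{E:normal}, and also $\|\nabla\phi\|_{C^j(Q_0)}\lesssim_j\rho$ for every $j$.

For \eqref{E:local used}, cut $Q_0$ into squares of side $r^{-\eps}$, at a cost of $r^{O(\eps)}$. On each square, $\phi$ differs from a Taylor polynomial $\psi$ of degree $O(1/\eps)$ by $O(r^{-2})$ in $C^2$. The Hessian determinants of $\phi$ and $\psi$ are then comparable on $\supp g_k$ (we may assume that $r$ is large). We expand $e^{it(\phi-\psi)}$ in a power series for $|t|\leq r$, and apply Corollary~\ref{C:local} for $\psi$ to each term.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al1} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003); arXiv:math/0104209.

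\bibitem{Al2} S. Alesker, \emph{Quaternionic Monge--Amp\`ere equations}, J. Geom. Anal. 13 (2003); arXiv:math/0208005.

\bibitem{Blocki} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{CairoEtAl} H. Cairo, I. Gottlieb Fenves, V. Kova\v c, I. Oliveira, D. Zakharov, and R. Zhang, \emph{Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces}, arXiv:2611.22465.

\bibitem{CKZ} A. Carbery, C. Kenig, and S. Ziesler, \emph{Restriction for homogeneous polynomial surfaces in $\R^3$}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Christ} M. Christ, \emph{Quasiextremals for a Radon-like transform}, preprint, 2011.

\bibitem{Chung} P.-h. Chung, \emph{The sharp Fourier extension estimate for the sphere}, arXiv:2611.11060.

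\bibitem{CS} S. Craig and B. Stovall, \emph{End-line Fourier restriction for hyperbolic surfaces in three dimensions}, arXiv:2611.17553.

\bibitem{DW} C. Demeter and S. Wu, \emph{Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$}, preprint.

\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem{Gressman} P. Gressman, \emph{On multilinear determinant functionals}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{GLX} S. Guo, D. Liu, and Y. Xi, \emph{Restriction estimates for surfaces with negative curvature in $\R^3$}, arXiv:2606.16766.

\bibitem{Guth1} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015).

\bibitem{Guth2} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).

\bibitem{Li} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$}, arXiv:2210.15015.

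\bibitem{LY} J. Li and T. Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv:2110.08441.

\bibitem{Oberlin} D. Oberlin, \emph{A uniform Fourier restriction theorem for surfaces in $\R^d$}, Proc. Amer. Math. Soc. 140 (2012).

\bibitem{OA1} OpenAI, \emph{Diagonal Fourier extension for positively curved surfaces in three dimensions}, preprint, September 2026.

\bibitem{OA2} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 2026.

\bibitem{Stovall} B. Stovall, \emph{Scale-invariant Fourier restriction to a hyperbolic surface}, Anal. PDE 12 (2019); arXiv:1710.07686.

\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).

\bibitem{Wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\end{thebibliography}

\end{document}
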